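\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[textheight=220mm,textwidth=150mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\B{\mathbb B}\def\cO{\mathcal O}\def\cT{\mathcal T}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cG{\mathcal G}\def\fM{\mathfrak M}\def\fg{\mathfrak g}
\def\fq{\mathfrak q}\def\fa{\mathfrak a}\def\ee{\mathbf e}
\def\Ga{\Gamma}\def\ov{\overline}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\NS}{NS}\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Tr}{Tr}

\title{Uniformity conjectures for semistable abelian varieties
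and K3 surfaces of Picard type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove Coleman's conjecture over a fixed number field for semistable
principally polarised abelian varieties of any dimension $g\geq 3$ on which the integers
of an imaginary quadratic field of odd discriminant act with signature $(g-1,1)$.
For the corresponding class of K3 surfaces we prove Shafarevich's conjecture, and we bound
the Galois invariant part of the geometric Brauer group up to elements of inert prime order.
The results are unconditional.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

This paper establishes cases of the uniformity conjectures of Coleman, Shafarevich and
V\'arilly-Alvarado for varieties which move in moduli spaces of large dimension.

Number fields are regarded as subfields of $\C$. We write $\Ga$ for the absolute Galois
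group of a number field $k$, and a bar denotes base change to $\bar k\subset\C$.

\medskip
\noindent{\bf Coleman's conjecture.} {\em Only finitely many rings arise as $\End(\ov A)$
when the dimension of the abelian variety $A/k$ and the degree $[k:\Q]$ are bounded.}

\medskip
\noindent{\bf Shafarevich's conjecture.} \cite{Sha} {\em Only finitely many lattices arise
as $\NS(\ov X)$ when $X/k$ is a K3 surface and $[k:\Q]$ is bounded.}

\medskip
\noindent{\bf V\'arilly-Alvarado's conjecture.} \cite{VA} {\em For a K3 surface $X/k$, the
order of the cokernel of $\Br(k)\to\Br(X)$ is bounded in terms of $[k:\Q]$ and $\NS(\ov X)$.}

\medskip
The algebraic part of this cokernel has bounded order, so for the last conjecture it
suffices to bound $\Br(\ov X)^\Ga$. Orr, Skorobogatov and Zarhin \cite{OSZ} showed that
the first conjecture implies the other two.

Let $\cO$ be the ring of integers of an imaginary quadratic field $K$ of odd discriminant.
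An abelian variety $A$ of dimension $g\geq3$ is {\em of Picard type} if, for some such $K$,
the variety $\ov A$ has a principal polarisation and an action of $\cO$ of signature
$(g-1,1)$ on which the Rosati involution induces complex conjugation. The moduli spaces are
quotients of the complex ball of dimension $g-1$. Examples are the Jacobians of the curves
$y^3=f(x)$ with $f$ separable of degree $4$, $5$ or $6$, and the intermediate Jacobians of
cyclic cubic threefolds \cite{ACT}.

\begin{main}\label{A}
Let $k$ be a number field, $S$ a finite set of primes of $k$, and $g\geq3$. The rings
$\End(\ov A)$, where $A/k$ is an abelian variety of Picard type of dimension $g$ with
semistable reduction outside $S$, fall into finitely many isomorphism classes.
\end{main}

A K3 surface $X$ is {\em of Picard type} if, for some $K$ as above, $\cO$ acts by Hodge
endomorphisms on the transcendental lattice $T$ of $X_\C$, and the intersection form on $T$
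is $-\Tr_{K/\Q}h$ for an $\cO$-valued Hermitian form $h$. This class contains all K3
surfaces with a non-symplectic automorphism of order $3$ fixing no curve of positive genus;
these have up to six moduli. It also contains infinitely many four-dimensional families,
whose N\'eron--Severi discriminants are unbounded (see the end of Section \ref{s5}).
We call $X$ {\em semistable} at a prime $\fq$ if the inertia group at $\fq$ acts unipotently
on $H^2(\ov X,\Q_\ell)$ for some $\ell$ prime to $\fq$.

\begin{main}\label{B}
Let $k$ and $S$ be as above. The lattices $\NS(\ov X)$, where $X/k$ is a K3 surface of
Picard type which is semistable outside $S$, fall into finitely many isomorphism classes.
\end{main}

\begin{main}\label{C}
There is a positive integer $c=c(k,S)$ such that, for every $X$ as in Theorem~\ref{B}, the
order of each element of $c\cdot\Br(\ov X)^\Ga$ is a product of distinct primes which are
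inert in $K$.
\end{main}

Thus the $\ell$-primary part of V\'arilly-Alvarado's conjecture holds in this class for every
$\ell$, and the contribution of all the split primes together is bounded.

The theorems fall short of the conjectures for Picard type in three ways. The field $k$ is
fixed, and not merely its degree. The primes of non-semistable reduction are fixed. Finally,
Theorem \ref{C} does not exclude classes of large inert prime order.

On the other hand, the primes of bad semistable reduction are arbitrary in number and size,
so the finiteness theorems of \cite{Fal83} and \cite{She} do not apply. For instance, take a
semi-abelian scheme over a projective $k$-variety of any dimension, whose abelian fibres are
of Picard type. Spreading it out shows that Theorem \ref{A} covers {\em all} its abelian
fibres over $k$-points.

\medskip
We turn to earlier work. The conjectures are known for varieties of CM type \cite{OS}. For
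one-parameter families, the conjectures of Coleman and Shafarevich are deduced in
\cite[Appendix]{OSZ} from the open image theorem of Cadoret and Tamagawa \cite{CT}, and
Cadoret and Charles \cite{CC} bound the $\ell$-primary Brauer group for a fixed $\ell$.
These arguments require the base to be a curve, and the last one gives no bound as $\ell$ varies.

The closest work to ours is that of Dimitrov and Ramakrishnan \cite{DR15,DR25}. For non-CM
{\em threefolds} of Picard type, semistable outside $S$, with $K\neq\Q(\sqrt{-3})$, and for a
fixed inert prime $\ell$, they bound the $r$ for which $A[\ell^r]$ has a full rational flag.
We take two ideas from them: applying Faltings's theorem to the Albanese variety of a ball
quotient, and using semistability to trivialise a character of finite order. Their method is
specific to surfaces, since it uses the representation theory of ${\rm U}(3)$ and treats the
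exceptional curves by the results of Cadoret and Tamagawa.

Assuming the Bombieri--Lang conjecture, Valloni \cite{Val} obtains non-density of rational
points in Noether--Lefschetz loci by lifting them to auxiliary covers, as we also do, and
Turcas \cite{Tur} obtains Serre uniformity for elliptic curves. According to
\cite[\S1.4]{Tur}, Alp\"oge has very recently announced the Bombieri--Lang conjecture,
without releasing a proof. Nothing below depends on it.

\medskip
The paper is organised as follows. Section \ref{s2} contains preliminaries. In Section
\ref{s3} we attach a holomorphic one-form on the ball to each torsion point, by
differentiating a theta function there. The construction goes back to Shimura \cite{Shi};
see also Kazhdan \cite{Kaz}. The key step is Proposition \ref{growth} in Section \ref{s4}:
on {\em every} subvariety of positive dimension, the forms attached to the multiples of a
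single $2$-adic vector, translated by constant torsion points, span an infinite-dimensional
space. Together with Faltings's theorem this gives Theorem \ref{A}.

The implications proved in \cite{OSZ} pass through abelian varieties which are not of Picard
type, so K3 surfaces need a separate argument. In Section \ref{s5} we prove Theorem \ref{B}
using van Geemen's half twist \cite{vG01} and a Hermitian form of the K3 version of Zarhin's
trick \cite{OS,She}. In Section \ref{s6} we prove Theorem \ref{C} by applying the same
construction to a sublattice of $T$ cut out by a Brauer class, in the spirit of \cite{vG05}.

\section{Preliminaries}\label{s2}

Write $K=\Q(\delta)\subset\C$, where $\delta=i\sqrt D$ and $-D$ is the odd discriminant of $K$.
The different of $K$ is $\delta\cO$. We put $\ee(t)=\exp(2\pi it)$ and $\hat M=M\otimes\hat\Z$.

\subsection{Hermitian lattices}

A {\em Hermitian lattice} is a finitely generated torsion-free $\cO$-module $L$ with a
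non-degenerate Hermitian form $h:L\times L\to\cO$, linear in the first variable. Put
$$L^\vee=\{x\in L_\Q: h(x,L)\subset\cO\},\qquad d(L)=|L^\vee/L|.$$
We call $L$ {\em self-dual} if $L^\vee=L$. The next lemma uses the gluing method of Nikulin \cite{Nik}.

\begin{lem}\label{glue}
Let $T$ be a Hermitian lattice of signature $(b-1,1)$. There are a positive definite
Hermitian lattice $N$ of rank $b+1$ with $d(N)=d(T)$, and a self-dual lattice $L$ with
$T\oplus N\subset L\subset T^\vee\oplus N^\vee$ and $L\cap N_\Q=N$.
\end{lem}
{\em Proof.} The lattice $P=T(-1)\oplus\langle(-1)^{b+1}\rangle$ has positive determinant.
Let $U$ be a positive definite Hermitian space over $K$ with the same dimension and
determinant, and let $N_0\subset U$ be any $\cO$-lattice. Hermitian spaces over $K\otimes\Q_p$
are classified by dimension and determinant, and for unramified $p$ self-dual lattices are
classified by rank \cite{Jac}. So there are isometries $\phi_p:P\otimes\Q_p\to U\otimes\Q_p$
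which carry $P\otimes\Z_p$ to $N_0\otimes\Z_p$ for almost all $p$.

Let $N\subset U$ be the lattice with completions $\phi_p(P\otimes\Z_p)$. The $\phi_p$ induce
an isomorphism $T^\vee/T\to N^\vee/N$ which changes the sign of the $K/\cO$-valued form. Take
$L$ to be the preimage of its graph. $\Box$

\subsection{Orbits on a torus}

Much stronger equidistribution results than the following are known, see \cite{BQ}, but the
case we need has a short proof.

\begin{lem}\label{orbit}
Let $\Lambda$ be a finitely generated torsion-free $\cO$-module of rank at least $2$. Let
$G\subset\Aut_\cO(\Lambda)$ be a subgroup such that $\Lambda_\Q$ is a simple $K[G']$-module
for every $G'\subset G$ of finite index. For every non-zero $v\in\Lambda\otimes\Z_2$ there is
an $a\in\cO\otimes\Z_2$ such that, for each $\varepsilon>0$, the $G$-orbit of
$$2^{-s}av\in(\Lambda\otimes\Q_2)/(\Lambda\otimes\Z_2)\subset\Lambda_\R/\Lambda$$
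is $\varepsilon$-dense in $\Lambda_\R/\Lambda$ for all large $s$.
\end{lem}
{\em Proof.} Let $\cG$ be the closure of $G$ in $\Aut(\Lambda\otimes\Z_2)$ and let $\fg$ be its
Lie algebra. For a non-zero $\phi\in\Hom_\Q(\Lambda_\Q,\Q)$ consider the closed set
$$\{(a,\gamma)\in(\cO\otimes\Z_2)\times\cG:\ \phi(\fg\,a\gamma v)=0\}.$$
Suppose it has an interior point. Then there are $\gamma_0\in\cG$ and an open subgroup $\cG'$
such that $\phi$ vanishes on the $K\otimes\Q_2$-span $U$ of $\fg\,\cG'\gamma_0v$. The rational
linear forms vanishing on $U$ constitute a non-zero $K[G\cap\cG']$-submodule of the dual of
$\Lambda_\Q$. By simplicity $U=0$. Hence $\gamma_0v$ is fixed by a subgroup of finite index in
$G$, which then fixes a non-zero vector of $\Lambda_\Q$. This contradicts simplicity, as the
rank is at least $2$.

By Baire's theorem there is therefore a vector $y=a\gamma v$ with $\phi(\fg y)=\Q_2$ for every
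non-zero $\phi$. No non-trivial character of $\Lambda_\R/\Lambda$ kills the image of $\fg y$,
so this image is dense. Choose a $\Z_2$-lattice $\fg_0$ in $\fg$, contained in
$4\End(\Lambda\otimes\Z_2)$, with $\exp(\fg_0)\subset\cG$. For $X\in\fg_0$ we have
$$\exp(2^{\lceil s/2\rceil}X)\,2^{-s}y\equiv 2^{-s}y+2^{-\lfloor s/2\rfloor}Xy
\pmod{\Lambda\otimes\Z_2}.$$
The groups $G$ and $\cG$ have the same orbits on $2$-power torsion points. So the orbit of
$2^{-s}av$ contains a coset of the image of $2^{-\lfloor s/2\rfloor}\fg_0y$. These images
increase with $s$ and their union is dense. $\Box$

\subsection{Abelian varieties}

We use the standard facts from \cite[Exp.~IX]{SGA7}. Semistable reduction is equivalent to a
unipotent action of inertia on a Tate module. It passes to abelian subvarieties and to field
extensions, and together with potentially good reduction it implies good reduction.
Whenever we enlarge $k$, we replace $S$ by the set of primes above it.

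\begin{lem}\label{hermite}
Fix $k$, $S$ and positive integers $g$, $n$. There is a finite extension $k'/k$ with the
following properties for every abelian variety $A/k$ of dimension at most $g$.

{\rm (i)} If $A$ is semistable outside $S$, all endomorphisms of $\ov A$ are defined over $k'$.

{\rm (ii)} If $A$ has good reduction outside $S$, all points of $A[n]$ are defined over $k'$.
\end{lem}
{\em Proof.} The group $\Ga$ acts on $\End(\ov A)$ through a finite group, of bounded order by
Minkowski's lemma. In (i), inertia groups outside $S$ act unipotently, hence trivially. In
(ii), the action on $A[n]$ is unramified outside $S$ and $n$. Apply the Hermite--Minkowski
theorem. $\Box$

\medskip
A {\em Picard triple} of dimension $g\geq3$ over a field containing $K$ is a principally
polarised abelian variety $(A,\lambda)$ with $\iota:\cO\to\End(A)$, such that the Rosati
involution sends $\iota(a)$ to $\iota(\bar a)$ and $\iota(a)$ has characteristic polynomial
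$(t-a)^{g-1}(t-\bar a)$ on $\Lie A$.

Over $\C$, the group $L=H_1(A,\Z)$ is a self-dual Hermitian lattice of signature $(g-1,1)$,
and the Riemann form is
$$\langle x,y\rangle=\Tr_{K/\Q}(h(x,y)/\delta).$$
Put $V=L_\Q$, and identify $V_\R$ with $W=V\otimes_K\C$. Let $\B\subset\mathbb P(W)$ be the
ball of negative lines. For $z\in\B$ let $J_z$ be the complex structure equal to $i$ on
$z^\perp$ and to $-i$ on $z$. The complex Picard triples with lattice $L$ are the tori
$A_z=(V_\R,J_z)/L$. There are finitely many $L$ for given $K$ and $g$. The moduli stack of
Picard triples is a smooth Deligne--Mumford stack over $K$. Its geometric components $\fM_L$
satisfy $\fM_L(\C)=[{\rm U}(L)\backslash\B]$.

We define the positive definite lattice
$$N(A_z)=L\cap z^\perp.$$
Every $K$-subspace of $N(A_z)_\Q$ defines an abelian subvariety of $A_z$ isogenous to a power
of the CM elliptic curve $\C/\cO$.

Let $\cL$ be the tautological line bundle on $\B$. The Riemann form identifies $V\otimes_\Q\C$
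with $W\oplus W^*$. The kernel $F_z$ of $V\otimes_\Q\C\to\Lie A_z$ is the sum of $z$ and its
annihilator. We obtain ${\rm U}(W)$-equivariant holomorphic isomorphisms
\begin{equation}\label{lie}
\Lie A_z=W/z\oplus z^*,\qquad \det\Lie A_z=\det W\otimes\cL_z^{-2},\qquad
T_z\B=\Hom(z,W/z).
\end{equation}

\section{One-forms on Picard modular varieties}\label{s3}

In this section $L$ is a self-dual Hermitian lattice of signature $(g-1,1)$ with $g\geq3$.

\subsection{Derivatives of the theta function}

Put $\alpha(l)=(-1)^{h(l,l)}$ for $l\in L$. Since $D$ is odd, $\Tr(a)\equiv\Tr(a/\delta)\pmod 2$
for all $a\in\cO$. Hence $\alpha(l_1+l_2)=\alpha(l_1)\alpha(l_2)(-1)^{\langle l_1,l_2\rangle}$.
Let $\cT$ be the space of smooth functions $f:V_\R\to\C$ such that
\begin{equation}\label{period}
f(w+l)=\alpha(l)\,\ee(\tfrac12\langle w,l\rangle)f(w)\qquad(l\in L).
\end{equation}
As $\alpha$ is ${\rm U}(L)$-invariant, ${\rm U}(L)$ acts on $\cT$.

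\begin{prop}\label{forms}
There are a character $\kappa$ of ${\rm U}(L)$ of finite order and holomorphic one-forms
$\eta_w$ on $\B$, indexed by $w\in V_\R$, with the following properties.

{\rm (i)} For each non-zero tangent vector $t$ of $\B$, the function $w\mapsto\eta_w(t)$ is a
non-zero element of $\cT$.

{\rm (ii)} $\gamma^*\eta_{\gamma w}=\kappa(\gamma)\eta_w$ for all $\gamma\in{\rm U}(L)$.

{\rm (iii)} $\kappa(u)=1$ whenever $(u-1)^2=0$.
\end{prop}
{\em Proof.} For $\xi\in V\otimes_\Q\C$ the operator
$\nabla_\xi=\partial_\xi+\pi i\langle w,\xi\rangle$ preserves $\cT$. Let $H_z$ be the Hermitian
form on $(V_\R,J_z)$ with imaginary part $\langle\,,\rangle$. A function $f\in\cT$ is killed by
$\nabla_\xi$ for all $\xi\in F_z$ exactly when $\exp(\pi H_z(w,w)/2)f(w)$ is holomorphic, that
is, when this product is a canonical theta function for the Appell--Humbert datum
$(H_z,\alpha)$. The polarisation is principal, so these $f$ form a line $\cM_z\subset\cT$.

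Choose a symplectic basis of $L$. It gives coordinates $w=(w',w'')\in\R^g\times\R^g$ with
$\langle w,l\rangle=w'\cdot l''-w''\cdot l'$. The images of the last $g$ basis vectors identify
$\Lie A_z$ with $\C^g$; let $\beta_z\in\det\Lie A_z$ be their exterior product. The image of
$\xi$ in $\Lie A_z$ is $\tau\xi'+\xi''$, where the period matrix $\tau=\tau(z)$ is holomorphic
in $z$. There are $c',c''\in\{0,\frac12\}^g$ with
$\alpha(l)=\ee(\frac12l'\cdot l''+c''\cdot l'+c'\cdot l'')$. The series
\begin{equation}\label{theta}
\Theta_z(w)=\ee(-\tfrac12w'\cdot w'')\sum_{m\in c'+\Z^g}
\ee\big(\tfrac12(m+w')\cdot\tau(m+w')+(m+w')\cdot w''+m\cdot c''\big)
\end{equation}
lies in $\cT$, and $\nabla_\xi$ multiplies its term of index $m$ by
$2\pi i\,(m+w')\cdot(\tau\xi'+\xi'')$. Thus $\Theta_z$ spans $\cM_z$. Moreover
$\nabla_\xi\Theta_z$ depends only on the image of $\xi$ in $\Lie A_z$, and is a non-zero element
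of $\cT$ when this image is non-zero.

Fix a generator of $\det W$. By (\ref{lie}), and because $\B$ is contractible, there is a
nowhere vanishing holomorphic section $\nu$ of $\cL$ with $\nu^{-2}=\beta$. For $t\in T_z\B$ we
have $t(\nu_z)\in W/z\subset\Lie A_z$, and we define
$$\eta_w(t)=(\nabla_{t(\nu_z)}\Theta_z)(w).$$
This is a holomorphic one-form satisfying (i). It depends only on the section
$\Theta\otimes\nu$ of $\cM\otimes\cL$, and does so linearly.

\smallskip
(ii) In classical notation $\Theta_z(w)$ equals
$\ee(\frac12w'\cdot(\tau w'+w''))\,\vartheta[c',c''](\tau w'+w'',\tau)$. A change of symplectic
basis multiplies $\beta_z$ by the usual determinant factor of automorphy $j(z)$. It multiplies
$\Theta_z$ by a scalar, which by the theta transformation formula \cite[\S8.6]{BL} is
$j(z)^{1/2}$ times an eighth root of unity. So the section $\Theta\otimes\nu$ is independent of
the basis, up to a constant eighth root of unity.

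An element $\gamma\in{\rm U}(L)$ carries $\Theta$ and $\beta$ to the objects attached to the
transformed basis, and acts on $\det W$ by an element of $\cO^\times$. Hence
$$(\Theta\otimes\nu)_{\gamma z}=\kappa(\gamma)\,\gamma\big((\Theta\otimes\nu)_z\big)$$
for a character $\kappa$ of order dividing $24$. This gives (ii).

\smallskip
(iii) Let $u\neq1$. The image $I$ of $u-1$ is an isotropic $K$-subspace of $V$, hence a $K$-line.
We may compute $\kappa(u)$ in any symplectic basis. Choose one in which $I\cap L$ is spanned by
the first two of the last $g$ basis vectors. Then $u(w',w'')=(w',w''+Qw')$, where $Q$ is a
symmetric integer matrix supported in its upper left $2\times2$ block. Since $\alpha$ is trivial
on $I\cap L$, the first two entries of $c'$ vanish. The identity $\alpha(ul)=\alpha(l)$ now shows
that $l'\cdot Ql'$ is even for all $l'\in\Z^g$. So $m\cdot Qm$ is even for all $m\in c'+\Z^g$.

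We have $\tau(uz)=\tau(z)-Q$. Replacing $(z,w)$ by $(uz,uw)$ in (\ref{theta}) multiplies the term
of index $m$ by $\ee(-\frac12m\cdot Qm)=1$. Thus $\Theta$ is $u$-invariant. For $r\in\R$ the
element $1+r(u-1)$ of ${\rm SU}(W)$ fixes the last $g$ basis vectors, hence the section $\beta$,
hence by continuity in $r$ the section $\nu$. Therefore $\kappa(u)=1$. $\Box$

\medskip
Put $\Delta=\ker\kappa$, and let $\Delta(n)$ be the subgroup of $\Delta$ acting trivially on $L/nL$.

\begin{lem}\label{invariant}
Let $x\in L$, $s\geq0$ and $w=2^{-s}x$. If $\gamma\in\Delta$ fixes $x$ modulo $2^{2s+1}L$, then
$\gamma^*\eta_w=\eta_w$.
\end{lem}
{\em Proof.} We have $\gamma w=w+2^{s+1}l$ with $l\in L$. So $\eta_{\gamma w}=\eta_w$ by
(\ref{period}). Apply Proposition \ref{forms}(ii). $\Box$

\medskip
The next lemma is a known form of Koecher's principle. We include the short proof.

\begin{lem}\label{extend}
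For $n\geq3$, every holomorphic one-form on $\Delta(n)\backslash\B$ extends holomorphically to
the smooth projective toroidal compactification.
\end{lem}
{\em Proof.} The group $\Delta(n)$ is neat. We recall the local picture from \cite{AMRT}. At a
cusp, $\B$ is the domain ${\rm Im}\,\zeta_0>|\zeta|^2$ in $\C\times\C^{g-2}$. The stabiliser acts by maps
$$(\zeta_0,\zeta)\mapsto(\zeta_0+2i\zeta\cdot\bar\mu+i|\mu|^2+r,\ \zeta+\mu),$$
where $r\in\R$ and $\mu$ runs through a lattice. The quotient of $\C^{g-2}$ by this lattice is the
boundary divisor. It is an abelian variety of positive dimension, with ample conormal bundle
$\mathcal N$ and local equation $q=\ee(\zeta_0/r_0)$ for some $r_0>0$.

Write the form as $\sum_{m\in\Z}q^m(f_m(\zeta)\,d\zeta_0+\omega_m)$, where the $\omega_m$ are
one-forms in $\zeta$. Each $f_m$ is a section of $\mathcal N^m$. So $f_0$ is constant and $f_m=0$
for $m<0$. For $m<0$ the coefficients of $\omega_m$ are then also sections of $\mathcal N^m$, and
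vanish. Finally,
$$\omega_0(\zeta+\mu)-\omega_0(\zeta)=-2if_0\,d\zeta\cdot\bar\mu.$$
The coefficients of $\omega_0$ have periodic derivatives, so they are affine functions. The left
side is thus $\C$-linear in $\mu$, and the right side is antilinear. Hence $f_0=0$ and the form is
regular along $q=0$. $\Box$

\subsection{Lifting semistable points}

Let $\fM_\Delta\to\fM_L$ be the finite \'etale cover with $\fM_\Delta(\C)=[\Delta\backslash\B]$.
It has a model over a number field.

\begin{prop}\label{lift}
Suppose that $k\supset K$ is a field of definition of this cover, and let $S$ be a finite set of
primes. There is a finite extension $k'/k$ such that every point of $\fM_L(k)$ which is
semistable outside $S$ lifts to $\fM_\Delta(k')$.
\end{prop}
{\em Proof.} Let $\ov{\mathcal A}_g$ be a toroidal compactification over $\Z$ of the moduli stack
$\mathcal A_g$. By \cite[Thm.~IV.5.7]{FC} it is proper and carries a semi-abelian scheme extending
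the universal family. Moreover, a principally polarised abelian variety with semistable
reduction over a Dedekind domain $R$ defines an $R$-point of $\ov{\mathcal A}_g$.

The morphism $\fM_L\to\mathcal A_{g,k}$ is finite. Normalise $\ov{\mathcal A}_{g,k}$ in $\fM_L$ and
resolve singularities. We get a smooth proper stack $\ov\fM\supset\fM_L$ with normal crossings
boundary, and a proper representable morphism $\ov\fM\to\ov{\mathcal A}_{g,k}$. The universal family
extends to a semi-abelian scheme over $\ov\fM$, so the local monodromy $u$ around each boundary
divisor satisfies $(u-1)^2=0$. By Proposition \ref{forms}(iii), $\fM_\Delta$ extends to a finite
\'etale cover of $\ov\fM$.

After enlarging $S$, the proper morphism and the \'etale cover spread out over the ring $R$ of
$S$-integers. A semistable $k$-point of $\fM_L$ gives an $R$-point of $\ov{\mathcal A}_g$, and hence
one of $\ov\fM$ by the valuative criterion. The fibre of the cover over it is a finite \'etale
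$R$-scheme of fixed degree. Conclude by the Hermite--Minkowski theorem. $\Box$

\section{Coleman's conjecture}\label{s4}

\subsection{One-forms on a subvariety}\label{s41}

For $m\geq2$ let $Y_m=\Delta(2^m)\backslash\B$, a smooth quasi-projective variety over $\ov\Q$.
Let $Z\subset Y_2$ be an irreducible closed subvariety of positive dimension. Choose an
irreducible analytic component $\tilde Z$ of its preimage in $\B$, with stabiliser
$\Delta_Z\subset\Delta(4)$. Put
$$V_0=\{x\in V: x\perp z\text{ for all }z\in\tilde Z\},\qquad V_1=V_0^\perp,\qquad L_i=L\cap V_i.$$
The lattice $L_0$ is positive definite, so $V=V_0\oplus V_1$, and $\Delta_Z$ acts trivially on $L_0$
by Minkowski's lemma. As $\tilde Z$ is not a point, $\dim_KV_1\geq2$.

For $z\in\tilde Z$, the lattices $L_1$ and $L_0$ define abelian subvarieties $B_z$ and $C_z$ of
$A_z$, respectively. The variety $C_z$ is independent of $z$ and is isogenous to a power of $\C/\cO$.

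\begin{lem}\label{simple}
For every subgroup $G\subset\Delta_Z$ of finite index, $V_1$ is a simple $K[G]$-module.
\end{lem}
{\em Proof.} The group $G$ is the monodromy group of the universal family over a finite \'etale
cover of the smooth locus of $Z$. By Deligne's theorems \cite[4.1.2, 4.2.6]{Del}, the module $V_1$
is semisimple, and $R=\End_{K[G]}(V_1)$ is a Hodge substructure of $\End(V_1)$ whose Hodge
decomposition is independent of the smooth point $z\in\tilde Z$.

Take orthogonal complements in $V_1\otimes_K\C$. Then $R\otimes_K\C$ is the sum of its
intersections with
$$\Hom(z^\perp,z),\qquad\End(z)\oplus\End(z^\perp),\qquad\Hom(z,z^\perp),$$
and these intersections do not depend on $z$. A non-zero element of the first would have image
$z$ for every $z$, which is impossible. The third is the adjoint of the first, so it vanishes too.
Hence $R$ preserves every $z$.

An idempotent $\pi\in R$ acts on all the lines $z$ by the same scalar, $0$ or $1$. Replacing $\pi$
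by $1-\pi$, assume it is $1$. The orthogonal complement of $\pi V_1$ in $V_1$ then lies in $V_0$, so
$\pi=1$. Thus $R$ has no non-trivial idempotents and $V_1$ is simple. $\Box$

\begin{prop}\label{growth}
Let $v\in L_1\otimes\Z_2$ be non-zero, and put $P=(\cO\otimes\Z_2)v+L_0\otimes\Z_2$. Let
$\Delta_m\subset\Delta$ be the pointwise stabiliser of the image of $P$ in $L/2^mL$. Let $\Omega_m$
be the space of restrictions to the smooth locus of $\tilde Z$ of the $\Delta_m$-invariant
holomorphic one-forms on $\B$. Then $\dim\Omega_m\to\infty$ as $m\to\infty$.
\end{prop}
{\em Proof.} The spaces $\Omega_m$ increase with $m$. Suppose that they all lie in $\Omega_{m_0}$.
Then the group $G=\Delta_Z\cap\Delta(2^{m_0})$ fixes each of their elements.

Call $w\in L[1/2]$ {\em admissible} if $w\equiv2^{-s}y\pmod{L\otimes\Z_2}$ for some $y\in P$ and
$s\geq0$. Choose $x\in L$ congruent to $y$ modulo $2^{2s+1}$. Then $w-2^{-s}x\in L$, so $\eta_w$ is a
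constant multiple of $\eta_{2^{-s}x}$. By Lemma \ref{invariant} its restriction lies in
$\Omega_{2s+1}$, and is therefore fixed by $G$.

Fix a smooth point $z\in\tilde Z$ and a non-zero $t\in T_z\tilde Z$. Put $f(w)=\eta_w(t)$ for
$w\in V_\R$. By Proposition \ref{forms}, $f$ is a non-zero element of $\cT$ and
$$f(\gamma w)=f(w)\quad\text{for all $\gamma\in G$ and all admissible $w$.}$$
By (\ref{period}), $|f|$ is a continuous function on the torus $A_z$.

Let $w_0\in L_0[1/2]$. By Lemma \ref{simple} we can apply Lemma \ref{orbit} to $L_1$, $G$ and $v$,
obtaining $a\in\cO\otimes\Z_2$. For each $s$ the function $|f|$ is constant on the set
$w_0+G\cdot2^{-s}av$. These sets become dense in $w_0+B_z$. By uniform continuity, $|f|$ is
constant on $w_0+B_z$.

By (\ref{period}), the function $x\mapsto f(w_0+x)$ on $V_{1,\R}$ is a continuous section of a line
bundle on $B_z$ whose first Chern class is, up to sign, the restriction of $\langle\,,\rangle$ to
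$L_1$. This class is non-zero, so the section has a zero. Hence $|f|$ vanishes on all of $w_0+B_z$.
The union of these cosets is dense in $A_z$, so $f=0$. This is a contradiction. $\Box$

\subsection{Subvarieties with good reduction}\label{s42}

Let $(A_j)_{j\geq1}$ be a sequence of Picard triples of dimension $g$ over $k\supset K$, all
semistable outside $S$. We may assume that $S$ contains the primes dividing $D$. By passing to a
subsequence and enlarging $k$, we arrange the following, using Lemma \ref{hermite} and
Proposition \ref{lift}:
\begin{itemize}
\item all the $A_j$ have the same lattice $L$;
\item all endomorphisms, hence all abelian subvarieties, of $\ov A_j$ are defined over $k$;
\item $A_j$ lifts to a point $x_j\in\fM_\Delta(k)$.
\end{itemize}
Lift each $x_j$ to $Y_2(\bar k)$. Let $Z$ be minimal among the closed subvarieties of $Y_2$ which
contain these lifts for infinitely many $j$, and discard the other $j$. Then $Z$ is irreducible,
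and every subsequence is Zariski dense in it.

Suppose that $\dim Z>0$, and use the notation of Section \ref{s41}. Lift $x_j$ further to a point
$z_j\in\tilde Z$. This identifies $A_{j,\C}$ with $A_{z_j}$. Write $B_j$ and $C_j$ for the abelian
subvarieties of $A_j$ corresponding to $B_{z_j}$ and $C_{z_j}$.

We use Faltings's theorem \cite{Fal94} in the following form: a geometrically irreducible closed
subvariety of an abelian variety, in which the points over some number field are Zariski dense,
is a translate of an abelian subvariety.

\begin{theo}\label{nogood}
For all but finitely many $j$, no non-zero abelian subvariety of $B_j$ has good reduction at all
primes outside $S$.
\end{theo}
{\em Proof.} Otherwise, after passing to a subsequence, every $B_j$ has such a subvariety $B'_j$.
Choose $v_j\in H_1(B'_{j,\C},\Z)\subset L_1$ not divisible by $2$. Passing to a subsequence again, we
may assume that $v_j$ converges to a non-zero $v\in L_1\otimes\Z_2$. By Proposition \ref{growth} we
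can fix $m\geq2$ with
\begin{equation}\label{big}
\dim\Omega_m>\dim Z.
\end{equation}
Discard the finitely many $j$ with $v_j\not\equiv v\pmod{2^m}$.

The variety $Y_m$ is a geometric component of the cover of $\fM_\Delta$ which parametrises
isomorphisms $L/2^mL\to A[2^m]$. It is a torsor over $\fM_\Delta$ under $\Delta/\Delta(2^m)$. Let
${\rm alb}:Y_m\to J$ be the restriction of an Albanese morphism of its toroidal compactification.
Choose a finite extension $k'/k$ over which $Y_m$, the group action and ${\rm alb}$ are defined.

The varieties $C_j$ have potentially good reduction, hence good reduction outside $S$. By Lemma
\ref{hermite}(ii) we may also assume that $B'_j[2^m]$ and $C_j[2^m]$ consist of $k'$-points for all $j$.

Let $y_j\in Y_m(\bar k)$ be the image of $z_j$. Since $x_j$ is rational, each
$\sigma\in\Gal(\bar k/k')$ moves $y_j$ by an element of $\Delta/\Delta(2^m)$. Up to inversion, this
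element is the automorphism of $A_j[2^m]=L/2^mL$ induced by $\sigma$. It fixes the images of
$\cO v_j$ and $L_0$, so it lies in $H=\Delta_m/\Delta(2^m)$. Therefore the morphism
$$\Phi=\sum_{\gamma\in H}{\rm alb}\circ\gamma:\ Y_m\longrightarrow J$$
sends every $y_j$ into $J(k')$.

The image $Z_m$ of $\tilde Z$ in $Y_m$ is an irreducible subvariety, finite over $Z$. Hence the $y_j$
are Zariski dense in $Z_m$. By Faltings's theorem the closure of $\Phi(Z_m)$ is a translate of an
abelian subvariety, of dimension at most $\dim Z$. So the restrictions to $Z_m$ of the forms
$\Phi^*\omega$, for $\omega\in H^0(J_\C,\Omega^1)$, span a space of dimension at most $\dim Z$.

By Lemma \ref{extend}, every $\Delta_m$-invariant holomorphic one-form $\eta$ on $\B$ descends to
${\rm alb}^*\omega$ for some $\omega$, and then $\Phi^*\omega=|H|\,\eta$. This contradicts
(\ref{big}). $\Box$

\subsection{Endomorphism rings}

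\begin{theo}\label{finite}
Fix $K$, $g\geq3$, a number field $k\supset K$ and $S$. As $A$ runs through the Picard triples of
dimension $g$ over $k$ which are semistable outside $S$, the rings $\End(\ov A)$ and the Hermitian
lattices $N(A_\C)$ fall into finitely many isomorphism classes.
\end{theo}
{\em Proof.} It is enough to show that every sequence $(A_j)$ has a subsequence along which both
objects are constant. Make the reductions of Section \ref{s42}. If $Z$ is a point there is nothing
to prove. Otherwise, discard the exceptions in Theorem \ref{nogood}.

A CM elliptic curve in $B_j$ would have good reduction outside $S$, so there is none. Hence
$V_1\cap z_j^\perp=0$, which gives $N(A_{j,\C})=L_0$. For the same reason
$\Hom(B_j,C_j)=\Hom(C_j,B_j)=0$. The algebra $\End(C_j)_\Q\subset\End(V_0)$ does not depend on $j$.
Since $\End(A_j)=\End(A_j)_\Q\cap\End(L)$, it remains to show that $\End(B_j)_\Q\subset\End(V_1)$
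does not depend on $j$.

Write $\End(B_j)_\Q=R^+\oplus R^-$ for its $K$-linear and $K$-antilinear parts, and put
$b=\dim_KV_1$. The variety $B_j$ has no non-zero proper $\cO$-stable abelian subvariety. Indeed, the
homology of such a subvariety, or that of its orthogonal complement, would lie in $z_j^\perp$.
So all non-zero elements of $R^+$ and of $R^-$ are invertible.

By Theorem \ref{nogood}, $B_j$ has bad semistable reduction at a prime $\fq\notin S$. The character
group of the toric part of the reduction is an $\cO$-module of some rank $r\geq1$. As $\fq\nmid D$,
the Lie algebra of the reduction is the sum of two eigenspaces for $\cO$, of dimensions $b-1$ and
$1$. The Lie algebra of the torus meets each of them in dimension $r$. So $r=1$. The division
algebra $R^+$ acts $K$-linearly on the rational character group, and hence $R^+=K$.

It follows that $\dim_KR^-\leq1$. A non-zero element of $R^-$ interchanges the two eigenspaces in
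$\Lie B_j$, so $R^-=0$ unless $b=2$. If $b=2$, identify $\wedge^2_KV_1$ with $K$ and define an
antilinear map $\phi$ by $h(x,\phi y)=x\wedge y$. It sends each complex line in $V_{1,\R}$ to its
orthogonal complement, so it commutes with $J_z$ for all $z\in\tilde Z$. Thus $R^-=K\phi$ for every
$j$. $\Box$

\medskip
\noindent{\em Proof of Theorem \ref{A}.} Apply Lemma \ref{hermite}(i) to the varieties
$A\times A^\vee$. We get one finite extension $k'/k$ over which all the polarisations and actions in
question are defined. The trace of $\delta$ on $\Lie A_{k'}$ is $\pm(g-2)\delta$, so $K\subset k'$.
This leaves finitely many fields $K$. Apply Theorem \ref{finite} to each of them. $\Box$

\section{Shafarevich's conjecture}\label{s5}

Let $X/k$ be a K3 surface of Picard type, semistable outside $S$. Let $T\subset H^2(X_\C,\Z(1))$ be
its transcendental lattice, of rank $b\leq10$ over $\cO$. The group $\Ga$ acts on $\hat T$. The dual
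of $T$ for the intersection form is $T^*=\delta^{-1}T^\vee$.

We work with motives for absolute Hodge cycles. The motive of a K3 surface lies in the Tannakian
category generated by abelian varieties and Artin motives, and over $\C$ the Hodge realisation of
this category is fully faithful \cite[II, 6.25 and 6.26]{DMOS}.

\begin{lem}\label{field}
There is a finite extension $k'/k$, depending only on $k$ and $S$, such that for every such $X$ the
group $\Gal(\bar k/k')$ acts trivially on $\NS(\ov X)$ and $\cO$-linearly on $\hat T$, and
$K\subset k'$.
\end{lem}
{\em Proof.} The Hodge endomorphisms of $T_\Q$ form a number field \cite{Zar}, of degree at most
$20$. They are absolute Hodge, so conjugation in $\End(T\otimes\Q_\ell)$ defines an action of $\Ga$ on
this field which is independent of $\ell$. This action and the action on $\NS(\ov X)$ factor through
finite groups of bounded order. Inertia groups outside $S$ act unipotently, hence trivially. The
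Hermite--Minkowski theorem gives a field $k'$ trivialising both actions. Through the de Rham
realisation, $K$ then acts on the $k'$-line $H^0(X_{k'},\Omega^2)$. So $K\subset k'$. $\Box$

\medskip
We replace $k$ by $k'$. Only finitely many $K$ occur, so we fix $K$. Enlarging $k$ and $S$, we also
fix an elliptic curve $E/k$ with $E(\C)=\C/\cO$, with its $\cO$-action defined over $k$ and with
good reduction outside $S$. These conventions remain in force in Section \ref{s6}. Note that $\Ga$
preserves the form $h$ on $\hat T$.

\begin{prop}\label{twist}
Let $T'\subset T$ be an $\cO$-sublattice of finite index such that $\Ga$ preserves $\hat T'$ and acts
trivially on $T'^\vee/T'$. Then there is a Picard triple $A$ over $k$ of dimension $2b+1$, semistable
outside $S$, with $d(N(A_\C))=d(T')$.
\end{prop}
{\em Proof.} The real plane underlying $T^{1,-1}\oplus T^{-1,1}$ is a negative complex line $z$ in
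$T_\R$, and $h$ is positive definite on $z^\perp$. An element $u$ of the unit circle of the Deligne
torus acts trivially on $z^\perp$ and by $u^{\pm2}$ on $z$. Conjugating $h$ and the action of $\cO$ if
necessary, we assume that it acts by $u^{-2}$.

Apply Lemma \ref{glue} to $T'$ to get $N$ and $L$. Give $N$ the trivial Hodge structure and the
trivial action of $\Ga$. By hypothesis, $\Ga$ preserves $\hat L$. On the Hodge structure
$L\otimes_\cO H_1(E_\C,\Z)$, whose underlying module is $L$, the element $u$ acts by $u$ on $z^\perp$
and by $\bar u$ on $z$. Hence
\begin{equation}\label{half}
H_1(A_z,\Z)\cong L\otimes_\cO H_1(E_\C,\Z)
\end{equation}
as Hodge structures. No non-zero vector of $T$ is orthogonal to $z$, so $N(A_z)=N$.

It remains to descend $A_z$ to $k$. The right side of (\ref{half}) is a lattice in the Betti
realisation of the motive $(\mathfrak t(X)\oplus N_\Q)\otimes_K\mathfrak h_1(E)$ over $k$, where
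$\mathfrak t(X)$ is the transcendental part of $\mathfrak h^2(X)(1)$. By full faithfulness,
(\ref{half}) is an isomorphism of motives over $\C$. Comparing it with its conjugate by
$\sigma\in\Aut(\C/k)$ gives a quasi-isogeny $f_\sigma:{}^\sigma\!A_z\to A_z$. On adelic Tate modules,
$f_\sigma\circ\sigma$ is the given action of $\sigma$ on $\hat L\otimes_{\hat\cO}H_1(E_\C,\hat\Z)$.

This action preserves the lattice, commutes with $\cO$, and multiplies the Riemann form by the
cyclotomic character. So the $f_\sigma$ are isomorphisms of Picard triples and satisfy the cocycle
condition.

Let $k_1/k$ be the finite Galois extension cut out by the action modulo $3$. For
$\sigma\in\Aut(\C/k_1)$ the map $f_\sigma$ respects a level $3$ structure. The corresponding point of
the fine moduli scheme is therefore $k_1$-rational, and by rigidity the resulting model over $k_1$
induces these $f_\sigma$. Galois descent from $k_1$ to $k$ now gives a model $A/k$ whose adelic Tate
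module is $\hat L\otimes_{\hat\cO}H_1(E_\C,\hat\Z)$ as a $\Ga$-module. For $\fq\notin S$ the inertia
group acts unipotently on its $\ell$-adic part for some $\ell$ prime to $\fq$. Hence $A$ is semistable
at $\fq$. $\Box$

\begin{cor}\label{bound}
There is a constant $C$, independent of $X$, such that $d(T')\leq C$ for every $T'$ as in Proposition
\ref{twist}.
\end{cor}
{\em Proof.} Apply Theorem \ref{finite} in the dimensions $3,5,\ldots,21$. $\Box$

\medskip
\noindent{\em Proof of Theorem \ref{B}.} The lattice $H^2(X_\C,\Z(1))$ is unimodular, so the
$\Ga$-module $T^*/T$ is isomorphic to the discriminant group of $\NS(\ov X)$. Hence $\Ga$ acts
trivially on it, and on its submodule $T^\vee/T$. By Corollary \ref{bound}, the discriminant of
$\NS(\ov X)$ has absolute value
$$|T^*/T|=D^b\,d(T)\leq D^{10}C.$$
Lattices of bounded rank and discriminant form finitely many isomorphism classes. $\Box$

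\medskip
\noindent{\bf Examples} Let $\varphi$ be a non-symplectic automorphism of order $3$ of a complex K3
surface. The orthogonal complement $T_\varphi$ of the invariant lattice is a module of some rank
$m$ over $\cO=\Z[\varphi]$, and it contains $T$. Since $\varphi$ acts trivially on the discriminant
group, we have $\delta T_\varphi^*\subset T_\varphi$. Write $|T_\varphi^*/T_\varphi|=3^a$.
By \cite[Thm.~0.1]{AST}, $\varphi$ fixes no curve of positive genus exactly when $a=m$, and this
occurs for $m\leq7$. In that case $T_\varphi=\delta T_\varphi^*$, which says that $h$ is $\cO$-valued
and self-dual on $T_\varphi$. So the surface is of Picard type. It has $m-1$ moduli.

Next, let $(T,h)$ be any Hermitian lattice of signature $(4,1)$. With the form $-\Tr h$ it is an even
lattice of signature $(2,8)$, so it embeds primitively in the K3 lattice \cite{Nik}. By surjectivity
of the period map, it is the transcendental lattice of a very general member of a four-dimensional
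family of K3 surfaces of Picard type.

\section{V\'arilly-Alvarado's conjecture}\label{s6}

We regard $T_\Q/T=\hat T_\Q/\hat T$ as a $\Ga$-module, and put $M=(T_\Q/T)^\Ga$. This is an
$\cO$-module. For $w\in T_\Q$ with class in $M$, and for $\sigma\in\Ga$, put
$$\psi_w(\sigma)=h(\sigma w-w,w)\in\hat\cO\otimes\Q.$$

\begin{lem}\label{order}
If $\psi_w(\Ga)\subset\hat\cO$, then the class of $w$ in $M$ has order at most $C$.
\end{lem}
{\em Proof.} Let $T'=\{x\in T:h(x,w)\in\cO\}$, so that $T'^\vee=T^\vee+\cO w$. The completion of
$T'^\vee$ is $\Ga$-stable, hence so is that of $T'$. By hypothesis $\sigma w-w\in\hat T'$. For
$y\in T^\vee$ we have $\sigma y-y\in\hat T$ and
$$h(\sigma y-y,w)=h(y,\sigma^{-1}w-w)\in\hat\cO,$$
so $\sigma y-y\in\hat T'$ as well. Thus $\Ga$ acts trivially on $T'^\vee/T'$. The class of $w$ is killed
by $d(T')$, which is at most $C$ by Corollary \ref{bound}. $\Box$

\begin{lem}\label{ideal}
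If an ideal $\fa\subset\cO$ kills the class of $w$ in $M$, then
$(\fa+\bar\fa)\,\psi_w(\Ga)\subset\hat\cO$.
\end{lem}
{\em Proof.} Put $x=\sigma w-w\in\hat T$ and $\psi=h(x,w)$. Then $\bar\fa\psi=h(x,\fa w)\subset\hat\cO$,
and by conjugation $\fa\bar\psi\subset\hat\cO$. Since $\sigma$ is an isometry,
$\psi+\bar\psi=-h(x,x)\in\hat\cO$. Hence $\fa\psi\subset\hat\cO$. $\Box$

\medskip
\noindent{\em Proof of Theorem \ref{C}.} Let $w$ have order $\ell^n$ in $M$, and put
$r=\ell^{\lceil n/2\rceil}$. By Lemma \ref{ideal}, $\psi_{rw}=r^2\psi_w$ takes values in $\hat\cO$.
Lemma \ref{order} gives $\ell^{\lfloor n/2\rfloor}\leq C$. So the $\ell$-primary part $M\{\ell\}$ has
exponent at most $\ell C^2$, and is killed by $\ell$ if $\ell>C$.

Now let $\ell=\mathfrak l\bar{\mathfrak l}$ be split in $K$. Then $M\{\ell\}$ is the sum of its
$\mathfrak l$-primary and $\bar{\mathfrak l}$-primary parts. An element of either part is killed by
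an ideal $\fa$ with $\fa+\bar\fa=\cO$. By Lemmas \ref{ideal} and \ref{order}, its order is at most $C$.
Hence $M\{\ell\}=0$ if $\ell>C$.

Choose an integer $c_1$, independent of $X$, which kills $M\{\ell\}$ for all $\ell\leq\max(C,D)$. Then
the order of every element of $c_1M$ is a product of distinct inert primes.

The Kummer sequence gives an isomorphism of $\Ga$-modules
$$\Br(\ov X)\cong\Hom(T,\Q/\Z)=T_\Q/T^*,$$
see \cite[\S6]{OSZ}. By Theorem \ref{B} there is an integer $c_2$, independent of $X$, which kills
$T^*/T$. So $c_2\Br(\ov X)^\Ga$ lies in the image of $M$, and we may take $c=c_1c_2$. Enlarging $k$
could only enlarge $\Br(\ov X)^\Ga$, so the result holds over the original field. $\Box$

\medskip
\noindent{\bf Remark} Suppose only that $\cO$ acts on $T$ by Hodge endomorphisms, as it does for
every non-symplectic automorphism of order $3$. Theorems \ref{B} and \ref{C} then hold for the
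surfaces which are semistable outside $S$ and for which the Galois module $T^*/\delta T$ is also
unramified outside $S$.

Indeed, by \cite{Zar} the intersection form is $-\Tr h_0$ for a Hermitian form $h_0$ with values in
$\delta^{-1}\cO$. Take $h=Dh_0$, so that $T^\vee=\delta^{-1}T^*$ and $T^\vee/T\cong T^*/\delta T$. Once
$\Ga$ acts trivially on $T^*/T$, its image in $\Aut(T^*/\delta T)$ has order at most
$|\Hom(T^*,T/\delta T)|$, which is bounded. By the Hermite--Minkowski theorem, this action becomes
trivial over a fixed extension of $k$. Corollary \ref{bound} then bounds $d(T)\geq|T^*/T|$, and the
arguments of this section apply unchanged.

\end{document}
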